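\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand\R{\mathbb R}
\newcommand\cI{\mathcal I}
\newcommand\cK{\mathcal K}
\newcommand\Id{\mathrm{Id}}
\newcommand\tr{\operatorname{tr}}
\newcommand\diag{\operatorname{diag}}
\newcommand\sech{\operatorname{sech}}
\newcommand\cn{\operatorname{cn}}
\newcommand\dn{\operatorname{dn}}
\newcommand\ip[2]{\langle #1,#2\rangle}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\title{Global instability of the problem of a triaxial rigid satellite in a gravitational field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the Newtonian motion of a point mass and a rigid body of small size $\ell$. The only assumption about the body is that its three principal moments of inertia are different. We prove that Kepler's ellipses are globally unstable in this problem. By exchanging energy with the rotation, the orbit can change its eccentricity in any prescribed way allowed by the conservation laws, and the body can escape to infinity or be captured. A change of order one takes time of order $\ell^{-2}\log(1/\ell)$, and this order is optimal. In the satellite approximation we prove that on every non-circular elliptic orbit the gravity-gradient torque can make the angular velocity grow like $(t/\log t)^{1/2}$, and that on a circular orbit it can turn a fast prograde spin into a retrograde one. The rates obtained in these two results are also optimal.
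\end{abstract}

\section{Introduction}

A point of mass $m_1$ and a rigid body of mass $m_2$ move in space under their mutual attraction. We fix the shape of the body and regard its size $\ell$ as a parameter. The shape is a probability measure $\varpi$ in the unit ball of $\R^3$ with its centre of mass at the origin. Relative to the point mass, the particle of the body labelled by $\xi$ is situated at $q+\ell R\xi$, where $q$ is the position of the centre of mass and $R\in\mathrm{SO}(3)$ is the attitude. We put $\kappa=m_1/(m_1+m_2)$ and direct the standard basis $a_1,a_2,a_3$ along the principal axes, so that
\[
I:=\frac1\kappa\int(|\xi|^2\Id-\xi\xi^T)\,d\varpi(\xi)=\diag(A,B,C).
\]
Throughout the paper the body is \emph{triaxial}, that is, $A<B<C$. No symmetry of $\varpi$ is required, and the masses are arbitrary.

For a vector $v$ let $\hat v$ be the matrix of the map $w\mapsto v\times w$. The angular velocity $\Omega$ is defined by $\dot R=R\hat\Omega$, and $M=I\Omega$. We write
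\[
r=|q|,\qquad s=q/r,\qquad m=RM,\qquad \cI=RIR^T .
\]
With a suitable unit of time, the Lagrangian divided by the reduced mass is
\[
\frac12|\dot q|^2+\frac{\ell^2}2\ip\Omega{I\Omega}+\int\frac{d\varpi(\xi)}{|q+\ell R\xi|}.
\]
The last term equals $1/r-\ell^2V$, where
\begin{equation}\label{eq:V}
V=\frac12\tr(Q\cI)+\frac{\ell}{r^{7}}P(R^Tq)+O(\ell^2r^{-5}),\qquad
Q=\frac{\kappa}{r^3}(3ss^T-\Id),
\end{equation}
and $P$ is a homogeneous cubic polynomial. We do not truncate this expansion. The equations of motion are
\begin{equation}\label{eq:sys}
\begin{aligned}
\dot q&=p,&\dot p&=-q/r^3-\ell^2\nabla_qV,\\
\dot R&=R\hat\Omega,\qquad&\dot M&=M\times\Omega+R^T(q\times\nabla_qV).
\end{aligned}
\end{equation}
They conserve the energy $h+\ell^2E$ and the angular momentum $J+\ell^2m$, where
\[
h=\frac12|p|^2-\frac1r,\qquad E=\frac12\ip M\Omega+V,\qquad J=q\times p .
\]
The osculating orbit has the normal $n=J/|J|$ and the Laplace vector $p\times J-s$. Its eccentricity $e$ and true anomaly $f$ satisfy
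\begin{equation}\label{eq:kep}
e^2=1+2h|J|^2,\qquad r=\frac{|J|^2}{1+e\cos f}.
\end{equation}
We choose the unit of length so that $|J|=1$ at $t=0$.

\begin{remark}
System \eqref{eq:sys} makes sense for $\ell=0$, where it is called the \emph{satellite approximation} \cite{Bel}. The orbit is then Keplerian, and the body rotates under the gravity-gradient torque $3\kappa r^{-3}s\times\cI s$. If, in addition, $e=0$, we obtain the system of Maciejewski and Przybylska \cite{MP} without the magnetic torque. It has the Jacobi integral $E-\ip mn$.
\end{remark}

A proof of non-integrability shows that a conservation law of a certain kind is missing. It does not tell us whether the quantities which are not conserved really change by large amounts. For system \eqref{eq:sys} we can ask whether an arbitrarily small body can leave its Keplerian ellipse, and whether the spin of a satellite can be reversed or grow without bound. The following facts are known.
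\begin{enumerate}
\item On a circular orbit an axially symmetric, non-spherical satellite is not integrable \cite{Aud,MP}, even in terms of real meromorphic functions \cite{MP}. Boucher \cite{Bou} proved that a triaxial satellite is not completely integrable in terms of complex meromorphic functions.
\item The planar rotations of a satellite on an elliptic orbit have bounded angular velocity, by KAM theory \cite{Lev}. A drift of the spin axis of a symmetric, almost spherical planet on an almost circular orbit was studied by Chierchia and Gallavotti \cite{CG}.
\item For $\ell>0$, conditions for boundedness and for escape in terms of the energy and the angular momentum were given by Scheeres \cite{Sch}. Beletskii and Giverts observed that a spacecraft which actively changes its length in step with the orbital motion can change its eccentricity, see \cite{Ess}.
\item Instability of the type discovered by Arnold \cite{Arn} has been established in some problems of three or more point masses, see for example \cite{CaG,CFG}. In particular, a large drift of a semi-major axis in the four-body problem is proved in \cite{CFG}.
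\item Generic time-periodic potential perturbations of chaotic geodesic flows have solutions with unbounded energy. This goes back to Mather, see \cite{BT,DLS,GT}. A related result for billiards close to a pulsating ellipse is proved in \cite{DFT}.
\end{enumerate}
The results in the last item do not apply to \eqref{eq:sys}. The geodesic flow in our problem is the integrable Euler top. Moreover, if $\ell=0$ and $q$ is frozen, we obtain Brun's problem, which is integrable too \cite{Bru,Bog}. Thus the usual first order splitting of separatrices vanishes identically.

Our aim is to answer the above questions affirmatively for every triaxial body, and to find the exact order of the time needed.
\begin{itemize}
\item For all small $\ell>0$ the eccentricity can visit any sequence of values in a given compact part of the range allowed by the conservation laws. Each transition takes time $O(\ell^{-2}\log(1/\ell))$ (Theorem~\ref{thm:orbit}). If the total energy is positive, the body can escape. It can also arrive from infinity and stay for ever on an almost circular orbit (Theorem~\ref{thm:escape}).
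\item For $\ell=0$ and every $e\in(0,1)$ there are solutions with $|M(t)|\asymp(t/\log t)^{1/2}$ (Theorem~\ref{thm:ell}).
\item For $\ell=0$ and $e=0$, the angle between $n$ and a spin of large magnitude $G$ can run through any sequence of values. Each transition takes time $O(G\log G)$ (Theorem~\ref{thm:circ}).
\end{itemize}
In all three cases we prove that no solution is faster by more than a constant factor.

The mechanism is the following. A body which rotates about its middle axis can flip over, and during a flip its moment of inertia about the spin direction exceeds $B$. If it flips only on selected arcs of its orbit, then it behaves like the spacecraft of Beletskii and Giverts, although it is rigid and nothing controls it. We show that the times of the flips can be prescribed by the choice of the initial condition. The idea of gaining energy by switching between two fast motions with different averages is taken from \cite{GT}. Our analysis of a flip is a version of the Poincar\'e--Melnikov method and of the separatrix map \cite{Tre}. A logarithmic factor in optimal diffusion times is familiar from a priori unstable systems \cite{BBB,Tre}. The proofs below do not use the theorems of these papers.

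Section~\ref{sec:av} contains estimates valid for all rapidly rotating solutions. In Section~\ref{sec:part} we describe the flips and compute the splitting of separatrices, and in Section~\ref{sec:flips} we construct solutions with prescribed flips. The theorems are stated and proved in Sections~\ref{sec:rot} and~\ref{sec:orb}. The proof of one technical lemma is given in the Appendix.

\section{Averaging theory}\label{sec:av}

Fix $\delta,\Gamma>0$. We consider states such that
\begin{equation}\label{eq:A}
|M|=G+O(1),\qquad 0\le\ell G\le\Gamma,\qquad |J|=1+O(\ell),\qquad \delta\le e\le2,
\end{equation}
where $G$ is large. Then $\ell=O(1/G)$, $r\ge1/4$ and $|p|\le4$. For $\ell=0$ we also allow $e=0$, and then measure $f$ from a fixed direction. The symbols $O$, $o$ and $\asymp$ refer to $G\to\infty$ and are uniform in all other variables. They may depend on the body, $\kappa$, $\delta$ and $\Gamma$. The same holds for the positive constants $c$ and $K$, whose values may change from line to line.

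A \emph{revolution} is a maximal time interval on which a continuous branch of $f$ lies in $[-\pi,\pi]$. It may be infinite. The increment of a quantity over a revolution is denoted by $\Delta$, with limits taken at infinite ends. In this section we assume \eqref{eq:A} at one moment of the revolution.

\begin{lemma}\label{lem:rev}
During a revolution $\int r^{-2}dt=O(1)$. The total variations of $m$ and $E$ are $O(1)$, and those of $J$ and of the Laplace vector are $O(\ell^2)$. At an infinite end $r\to\infty$ and $\lim h\ge0$. Finally, $\Delta Q=O(\ell^2)$.
\end{lemma}
\begin{proof}
We have $\nabla_qV=O(r^{-4})$, $\dot m=q\times\nabla_qV$ and $\dot E=\ip{\nabla_qV}p$. The derivatives of $J$ and of the Laplace vector are $O(\ell^2r^{-3})$, and $\dot f=|J|r^{-2}+O(\ell^2r^{-3})$. Taking $f$ as the independent variable, we obtain the first two assertions. Since $\dot r$ is bounded, the convergence of $\int r^{-2}dt$ forces $r\to\infty$ at an infinite end, and then $\lim h\ge0$. Thus at every end $1/r=\max(1-e,0)/|J|^2$, while at a finite end $-s$ is the direction of the pericentre. This gives the last assertion.
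\end{proof}

We denote the direction of the spin, and the moment of inertia about it, by
\[
u=m/|m|,\qquad \mu=\ip u{\cI u}.
\]
During a revolution $u$ varies by $O(1/G)$. The next lemma shows that $\mu$ governs the evolution of $E$ and $u$. Averaged equations of this kind go back to Beletskii and Chernous'ko \cite{Bel,Che}. We need an error estimate which remains valid near the separatrices. Put
\[
Z_s(u)=\ip su\,s\times u,\qquad \omega_0=\tfrac32\pi\kappa(A+C-2B).
\]

\begin{lemma}\label{lem:bal}
For every revolution and every constant $\mu_0\in[A,C]$,
\begin{equation}\label{eq:dE}
\Delta E=\frac34\int(\mu-\mu_0)\ip u{\dot Qu}\,dt+O(G^{-1}).
\end{equation}
For every finite revolution,
\begin{equation}\label{eq:du}
\Delta u=\frac{\omega_0}G\ip un\,n\times u+\frac{9\kappa}{2G}\int(\mu-B)\frac{Z_s(u)}{r^3}\,dt+O(G^{-2}).
\end{equation}
On the right-hand sides $u$ and $n$ may be frozen at any moment of the revolution.
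\end{lemma}
\begin{proof}
Comparing entries we find $ABC\,[\hat\Omega,I^{-1}]=[I,\hat M]$. Therefore the bounded matrix $N=ABC\,\cI^{-1}$ satisfies, whatever the torque is,
\begin{equation}\label{eq:N}
\dot N=|m|\,[\cI,\hat u].
\end{equation}
The operator $\Theta\mapsto[\Theta,\hat u]$ is skew-symmetric on the space of symmetric matrices, and its kernel is spanned by $\Id$ and $uu^T$. Its inverse on the orthogonal complement of the kernel, extended by zero, is an operator $\mathcal T_u$ which depends smoothly on $u$. Splitting $\cI$ into its two components, we obtain from \eqref{eq:N}
\begin{equation}\label{eq:split}
\cI=\tfrac12(3\mu-\tr I)uu^T+\tfrac12(\tr I-\mu)\Id+|m|^{-1}\mathcal T_u\dot N .
\end{equation}
By \eqref{eq:V},
\[
\dot E=\tfrac12\tr(\dot Q\cI)+O(\ell r^{-2}),\qquad
\dot m=3\kappa r^{-3}s\times\cI s+O(\ell r^{-2}).
\]
We substitute \eqref{eq:split} into these equations. The coefficients of $\cI$ are bounded and have total variation $O(1)$, by Lemma~\ref{lem:rev}. Hence an integration by parts shows that the last term of \eqref{eq:split} contributes $O(1/G)$. As $\tr Q=0$, we get
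\begin{align*}
\Delta E&=\frac14\int(3\mu-\tr I)\ip u{\dot Qu}\,dt+O(G^{-1}),\\
\Delta m&=\frac{3\kappa}2\int(3\mu-\tr I)r^{-3}Z_s(u)\,dt+O(G^{-1}).
\end{align*}
Freezing $u$ changes the integrals by $O(1/G)$. Now \eqref{eq:dE} follows from $\Delta Q=O(\ell^2)$. For a finite revolution
\[
\int r^{-3}ss^T\,dt=\int_{-\pi}^{\pi}(1+e\cos f)ss^T\,df+O(\ell)=\pi(\Id-nn^T)+O(\ell).
\]
Up to $O(G^{-2})$, the vector $\Delta u$ is the component of $\Delta m/G$ orthogonal to $u$. This gives \eqref{eq:du}.
\end{proof}

All our optimality statements come from the following bound.

\begin{lemma}\label{lem:limit}
For every revolution $|\Delta E|\le K/\log G$.
\end{lemma}
\begin{proof}
First consider the free Euler equations on the unit sphere, where $\mu=\ip M{IM}$. In Jacobi's solution \cite[\S37]{LL} one of $M_1,M_3$ is a multiple of $\cn\omega t$, the other is a multiple of $\dn\omega t$, and $\omega^2\ge(B-A)(C-B)/(AB^2C)$. Hence $|\mu-B|\le K\dn^2\omega t$. The integral of $\dn^2\omega t$ over its period, which is also a period of $\mu$, is at most $\pi/\omega$. Let $\bar\mu(w)$ be the time average of $\mu$ on the level $\ip M{I^{-1}M}=w$. It follows that the integral of $\mu-\bar\mu(w)$ over any time interval is bounded by a constant independent of $w$. This is also true on the level of the separatrices, where $\bar\mu=B$.

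Now take a solution of \eqref{eq:sys}. In the time $Gt$ the vector $M/|M|$ satisfies the free equations with an error $O(1/G)$. The value of $w$ at this vector has the derivative $\dot w=O(r^{-3}/G)$, so it equals $w_0+O(1/G)$ during the whole revolution, where $w_0$ is one of its values. Since $w$ is linear in the squares of the coordinates, $M/|M|$ is always within $O(G^{-1/2})$ of the level $w=w_0$.

By Gronwall's inequality there is $\eta>0$ such that, on every interval of length $\eta\log G$ in the time $Gt$, the vector $M/|M|$ is within $O(G^{-1/4})$ of a free solution on this level. So the mean value of $\mu$ over such an interval is $\bar\mu(w_0)+O(1/\log G)$. We divide the revolution into such intervals and apply \eqref{eq:dE} with $\mu_0=\bar\mu(w_0)$. The function $\ip u{\dot Qu}$ has bounded $L^1$ norm and bounded variation, and the lemma follows.
\end{proof}

\section{Particular solutions and splitting of separatrices}\label{sec:part}

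Let us introduce the constants
\[
\alpha=\frac1A-\frac1B,\quad \beta=\frac1B-\frac1C,\quad
\lambda=\sqrt{\alpha\beta},\quad \nu=\frac1{\lambda B},\quad k=\frac{B(C-A)}4,
\]
and the coordinates $x,y,z$ given by
\[
M=xd_++yd_-+za_2,\qquad d_\pm=\frac{\sqrt\beta\,a_1\mp\sqrt\alpha\,a_3}{\sqrt{\alpha+\beta}} .
\]
The last equation of \eqref{eq:sys} becomes
\begin{equation}\label{eq:xyz}
\dot x=\lambda zx+T_+,\qquad \dot y=-\lambda zy+T_-,\qquad \dot z=\lambda(y^2-x^2)+T_0 .
\end{equation}
The components $T_\pm,T_0$ of the torque are functions of $q$, $R$ and $\ell$, bounded together with their derivatives for $r\ge1/6$ and small $\ell$. We also have
\begin{equation}\label{eq:Exy}
E=\frac{|M|^2}{2B}+\frac{2\lambda^2}{\alpha+\beta}\,xy+V,\qquad
xy=\frac{\alpha+\beta}4\Bigl(\frac{M_1^2}\beta-\frac{M_3^2}\alpha\Bigr).
\end{equation}

Let $b=Ra_2$ be the middle axis of the body, and let $U=R^TQR$. The first term of \eqref{eq:V} contributes $\beta BC\,U_{23}$ to $\dot M_1$ and $\alpha AB\,U_{12}$ to $\dot M_3$. Hence it contributes $2k(\Omega_1U_{23}-\Omega_3U_{12})=2k\ip{\dot b}{Qb}$ to the derivative of $xy$. The second term of \eqref{eq:V} contributes $\ell r^{-7}P_\pm(R^Tq)$ to $T_\pm$, where $P_\pm$ are homogeneous cubic polynomials. Thus
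\begin{equation}\label{eq:brun}
\frac d{dt}\bigl(xy-k\ip b{Qb}\bigr)=-k\ip b{\dot Qb}+\frac{\ell}{r^7}(xP_-+yP_+)+O(\ell^2|M|).
\end{equation}
For $\ell=0$ and constant $Q$ this identity expresses the integrability of Brun's problem.

The free top has the particular solutions
\begin{equation}\label{eq:flip}
x=G\sech\sigma,\quad y=0,\quad z=-G\tanh\sigma,\quad R=SF(\sigma),\qquad \sigma=\lambda Gt,
\end{equation}
where $S\in\mathrm{SO}(3)$ is constant and
\[
F(\sigma)=\exp(\nu\sigma\hat a_2)\exp(\psi\hat d),\qquad d=d_+\times a_2,\qquad \psi=2\arctan(\exp\sigma).
\]
Indeed, $I^{-1}d_+=d_+/B+\lambda d$, so that $\Omega/(\lambda G)=\nu M/G+(\sech\sigma)d$. This is the angular velocity of $F$, because $d\psi/d\sigma=\sech\sigma$ and $\exp(-\psi\hat d)a_2=M/G$. We call \eqref{eq:flip} a \emph{flip}.

Suppose that data $(q,p,R,\gamma)$ with $q\neq0$ are given; later $\gamma$ will be $\ell G$. Put $S=R\exp(g\hat a_2)$, where $g$ is an angle. Along the flip with this $S$ we have $u=Ra_2$ and
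\begin{equation}\label{eq:b}
b=-(\tanh\sigma)\,u+(\sech\sigma)\,v(g+\nu\sigma),\qquad v(g)=-R\exp(g\hat a_2)d_+ .
\end{equation}
Guided by \eqref{eq:brun}, we define the \emph{splitting function} $\Phi=\Phi_2+\gamma\Phi_3$ by
\begin{align*}
\Phi_2(g)&=\frac k\lambda\int_{-\infty}^\infty\bigl(\ip u{\dot Qu}-\ip b{\dot Qb}\bigr)\,d\sigma,\\
\Phi_3(g)&=\frac1{\lambda r^7}\int_{-\infty}^\infty P_-\bigl(F(\sigma)^TS^Tq\bigr)\sech\sigma\,d\sigma .
\end{align*}
Here $q$ and $p$ are constant, and $\dot Q$ is the derivative of $Q$ at $q$ in the direction $p$. The function $\Phi$ is a trigonometric polynomial in $g$ of degree at most three. We compute $\Phi_2$ from \eqref{eq:b}, using $\tr\dot Q=0$ and
\[
\int_{-\infty}^\infty\frac{\tanh\sigma\sin\nu\sigma}{\cosh\sigma}\,d\sigma=\frac{\pi\nu}{\cosh(\pi\nu/2)},\qquad
\int_{-\infty}^\infty\frac{\cos2\nu\sigma}{\cosh^2\sigma}\,d\sigma=\frac{2\pi\nu}{\sinh\pi\nu}.
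\]
With $v=v(g)$ and $v'=u\times v$ the result is
\begin{equation}\label{eq:Phi2}
\frac\lambda k\Phi_2=3\ip u{\dot Qu}+\frac{2\pi\nu\,\ip u{\dot Qv'}}{\cosh(\pi\nu/2)}
-\frac{\pi\nu}{\sinh\pi\nu}\bigl(\ip v{\dot Qv}-\ip{v'}{\dot Qv'}\bigr).
\end{equation}
The three terms are the harmonics of orders $0$, $1$ and $2$.

After a flip $z$ is negative. We then \emph{relabel} the axes of the body, replacing $(R,M)$ by $(RD,DM)$ with $D=\diag(1,-1,-1)$. This replaces $(x,y,z)$ by $(y,x,-z)$ and $\varpi$ by its image under $D$. It does not change $I$, $m$, $\mu$ or $E$. We say that the data $(q,p,R,\gamma)$ are \emph{admissible} if $\Phi$ has a simple zero, both for $\varpi$ and for its image. This is an open condition.

\begin{lemma}\label{lem:adm}
Let $J\ne0$ and $u=Ra_2$. The data are admissible in each of the following cases:
\begin{enumerate}
\item[(a)] $\gamma=0$ and $\ip u{\dot Qu}=0$;
\item[(b)] $u=n$ and $\ip qp=0$, with arbitrary $\gamma$.
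\end{enumerate}
\end{lemma}
\begin{proof}
A non-zero trigonometric polynomial with zero mean changes sign at two points at least. If it has no simple zero, then both points are zeros of multiplicity at least three. This is impossible if its degree is at most two. If the degree is three, the polynomial must be $c_1(\cos(g-g_0)-c_2)^3$. Its mean is $-c_1c_2(\frac32+c_2^2)$, so $c_2=0$ and the second harmonic is absent.

We have $\dot Q\ne0$, because $\ip{n\times s}{\dot Qs}=3\kappa|J|r^{-5}$. In case (a), formula \eqref{eq:Phi2} shows that $\Phi$ is non-zero, has zero mean, and has degree at most two.

In case (b) we have $\dot Q=3\kappa r^{-5}(qp^T+pq^T)$ and $\dot Qu=0$, so $\Phi_2$ is a non-zero pure second harmonic. Since $R^Tq$ is orthogonal to $a_2$, the shift $g\mapsto g+\pi$ changes the sign of $S^Tq$. Hence $\Phi_3$ contains only odd harmonics. So $\Phi$ has zero mean and a non-zero second harmonic.
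\end{proof}

\section{Solutions with prescribed flips}\label{sec:flips}

For a large number $G$ we use the variables
\[
X=G^{1/2}x,\qquad Y=G^{1/2}y,\qquad \zeta=(z,R,q,p),\qquad \tau=\lambda Gt .
\]
From now on a prime denotes $d/d\tau$. A variation of $R$ is written as $\hat\vartheta R$ and measured by $|\vartheta|$. If a $C^1$ curve in the phase space is a graph over an interval of values of $X$, its \emph{slope} is the norm of the derivative of $(Y,\zeta)$ with respect to $X$.

Put $L=\exp(4\pi/\nu)$. A \emph{horizontal curve of scale} $G$ is a graph over $|X|\le L$ on which $|Y|$ and the slope do not exceed $G^{-1/3}$, and $z=G$ at $X=0$. The point with $X=0$ is its \emph{centre}. The simplest example is
\begin{equation}\label{eq:init}
M=Ga_2+G^{-1/2}Xd_+,\qquad |X|\le L,\qquad (R,q,p)\ \text{fixed}.
\end{equation}

The first lemma describes the motion near the rotation about the middle axis.

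\begin{lemma}\label{lem:box}
Fix $a\in(0,1)$, and let $G$ be large and $\ell G\le\Gamma$. Consider a graph over $|X|\le a$ on which $|z-G|\le1$, $r\ge1/5$, $|p|\le5$, and both $|Y|$ and the slope are at most $1/a$. Let $\log G\le\tau_1\le5\log G$. Then the graph contains an arc which stays in the region $|X|\le2L$, $|Y|\le2/a$ for $0\le\tau\le\tau_1$, and whose image at time $\tau_1$ is a horizontal curve.
\end{lemma}
\begin{proof}
As long as a solution stays in this region and $\tau\le\tau_1$, the derivatives $z',q',p'$ are $O(1/G)$, and \eqref{eq:xyz} gives
\[
X'=X+O(G^{-1/2}),\qquad Y'=-Y+O(G^{-1/2}).
\]
Thus solutions can leave only through the faces $X=\pm2L$, which they cross transversally. The two ends of the graph leave through opposite faces within a bounded time. The points which leave before $\tau_1$ through the one face and through the other form two disjoint open sets. Hence there is a closed arc between them which stays in the region, and whose ends lie on opposite faces at time $\tau_1$. At this time $Y=O(G^{-1/2})$ on the arc.

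Consider the variational equations along solutions starting on the arc. Let $w_1$ be the variation of $X$, and $w_2$ that of $(Y,\zeta)$. The vector $\vartheta'$ is the image of the variation of $M$ under $RI^{-1}/(\lambda G)$. Together with \eqref{eq:sys} and \eqref{eq:xyz}, this shows that the matrix of the variational equations is $\diag(1,-1,0,\dots,0)+O(G^{-1/2})$. Therefore $\rho=|w_2|/|w_1|$ satisfies
\[
\rho'\le-\rho+KG^{-1/2}(1+\rho)^2 .
\]
So $\rho$ remains at most $1/a$, the component $w_1$ never vanishes, and $\rho(\tau_1)=O(G^{-1/2})$. The image of the arc is a graph over $|X|\le2L$ with slope $O(G^{-1/2})$. As the new scale we take the value of $z$ at $X=0$, which is $G+O(1)$, and we shorten the arc accordingly.
\end{proof}

The second lemma describes a flip. It is proved in the Appendix.

\begin{lemma}\label{lem:pass}
Let $\tau_0=3\log G+2\log2$ and $\gamma=\ell G$. Consider initial conditions with $1\le X\le L$, $|Y|\le1$, $|z-G|\le1$, and with $(q,p,R,\gamma)$ in a fixed compact set on which $q\ne0$. The values at time $\tau_0$, marked by a bar, satisfy
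\begin{equation}\label{eq:pass}
\begin{gathered}
\bar X=1/X+o(1),\qquad \bar Y=X\bigl(XY+\Phi(g)\bigr)+o(1),\\
\bar z=-z+o(1),\qquad(\bar q,\bar p)=(q,p)+o(1),
\end{gathered}
\end{equation}
where $g=\nu\log(2G^{3/2}/X)$. The errors are small in the $C^1$ norm with respect to $(X,Y,\zeta)$, and the first derivatives of $\bar R$ are bounded. For $0\le\tau\le\tau_0$ and $\sigma=\tau-g/\nu$,
\begin{equation}\label{eq:close}
M/G=(\sech\sigma)\,d_+-(\tanh\sigma)\,a_2+O(G^{-1/3}).
\end{equation}
\end{lemma}

Together the two lemmas give the basic step of our construction. Put $\chi=\frac25\lambda^2ABC$.

\begin{lemma}\label{lem:step}
Let $\cK$ be a compact set of admissible data, and let $G$ be large. Take a horizontal curve of scale $G$ whose centre satisfies \eqref{eq:A}, and follow it during the time $0\le\tau\le5\log G$.
\begin{enumerate}
\item[(a)] \emph{(Rest.)} It contains an arc whose final image is a horizontal curve. Along the solutions starting on this arc $\mu-B=O(G^{-3})$.
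\item[(b)] \emph{(Flip.)} If $(q,p,R,\ell G)\in\cK$ at the centre, it also contains an arc whose final image, after relabelling, is a horizontal curve. Along the solutions starting on this arc both $\mu-B$ and $|\mu-B|$ have the mean value $(\chi+o(1))/\log G$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from Lemma~\ref{lem:box}, since $\mu-B=O((x^2+y^2)/|M|^2)$.

For (b) we apply Lemma~\ref{lem:pass} to the part $1\le X\le L$ of the curve. Along it $\bar Y=X\Phi(g)+o(1)$ in the $C^1$ norm with respect to $X$, where $\Phi$ is computed at the centre. By compactness of $\cK$, the function $\Phi$ has a zero at which $|d\Phi/dg|\ge c$, and its second derivative is bounded. The angle $g$ covers two full periods, so this zero is attained at a distance at least $c$ from the ends of $[1,L]$. Consequently, for some $a>0$ depending only on $\cK$, there is an arc on which $|d\bar Y/dX|\ge c$ and $\bar Y$ runs through $[-a,a]$. After relabelling, and after decreasing $a$, its image satisfies the assumptions of Lemma~\ref{lem:box}. We apply that lemma with $\tau_1=5\log G-\tau_0$.

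Finally, $\ip{d_+}{Id_+}-B=\lambda^2ABC$. Thus \eqref{eq:close} gives $\mu-B=\lambda^2ABC\sech^2\sigma+O(G^{-1/3})$ up to time $\tau_0$, and afterwards $\mu-B=O(G^{-3})$. Since $\int\sech^2\sigma\,d\sigma=2$, the mean values are as stated.
\end{proof}

We iterate Lemma~\ref{lem:step}, starting from \eqref{eq:init} and choosing at each step a rest or, when it is permitted, a flip. The arcs, pulled back to the first curve, are compact and nested. A common point of them gives a solution which performs all the steps. The total duration of the steps is infinite, because $\dot m$ is bounded.

At the beginning of each step such a solution is within $O(G^{-1/3})$ of the current centre in the variables $\zeta$, and $u=Ra_2+o(1)$. So our choices may depend on the current values of $|M|$, $u$, $q$ and $p$, provided that we tolerate errors $o(1)$ in these values. The estimates below hold for every solution which has performed the steps made so far, and in particular for the solution through the current centre. This is how the assumptions of Lemma~\ref{lem:step} are verified inductively. By \eqref{eq:brun}, $xy=O(1)$ during each step, so \eqref{eq:Exy} gives
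\begin{equation}\label{eq:EM}
E=\frac{|M|^2}{2B}+O(1).
\end{equation}

A \emph{window} is an interval $W$ of true anomalies, of length independent of $G$, on which $r\le2$. To \emph{use} $W$ in a revolution means to flip in the steps which begin with the anomaly of the centre in $W$, and to rest in all other steps. This is possible if the corresponding data lie in $\cK$. As the steps are short, Lemma~\ref{lem:step} turns the integrals in Lemma~\ref{lem:bal} into Riemann sums. With $\mu_0=B$ we obtain
\begin{align}
\Delta E&=\frac{3\chi}{4\log G}\Bigl(\int_{f\in W}\ip u{\dot Qu}\,dt+o(1)\Bigr),\label{eq:wE}\\
\Delta u&=\frac{\omega_0}G\ip un\,n\times u+\frac{9\kappa\chi}{2G\log G}\Bigl(\int_{f\in W}\frac{Z_s(u)}{r^3}\,dt+o(1)\Bigr),\label{eq:wu}
\end{align}
where \eqref{eq:wu} requires a finite revolution. In a revolution without flips $\Delta E=O(1/G)$, and the last term of \eqref{eq:wu} is replaced by $O(G^{-2})$.

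\section{Instability of the rotation}\label{sec:rot}

We begin with the circular orbit. Let $i$ be the \emph{obliquity}, that is, the angle between $u$ and $n$.

\begin{theorem}\label{thm:circ}
Let $A<B<C$, $\ell=0$ and $e=0$. For every $\delta>0$ there are $G_0$ and $K$ such that the following holds for all $G\ge G_0$.
\begin{enumerate}
\item[(a)] For every sequence $i_0,i_1,\dots$ in $[0,\pi]$ there are a solution with $\bigl||M(t)|-G\bigr|\le K$ for $t\ge0$ and times $0=t_0<t_1<\cdots$ such that
\[
|i(t_j)-i_j|<\delta,\qquad t_{j+1}-t_j\le KG\log G .
\]
\item[(b)] Every solution with $|M(0)|=G$ needs time at least $K^{-1}G\log G$ to change its obliquity by $\delta$.
\end{enumerate}
\end{theorem}
\begin{proof}
We may assume that $\delta$ is small and move the $i_j$ into $[\delta/2,\pi-\delta/2]$. Let $\varphi\in[-\pi/2,\pi/2]$ be the azimuth of $u$ in the orbital plane, taken modulo $\pi$. Then
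\[
\ip u{\dot Qu}=-3\kappa\sin^2i\,\sin2(f-\varphi).
\]
By Lemma~\ref{lem:adm}(a) there is a small $\eta>0$ such that the data with $\gamma=0$, $|f-\varphi|\le2\eta$ and $\delta/4\le i\le\pi-\delta/4$ are admissible. We take them as $\cK$. In each revolution we can use the window $[\varphi-\eta,\varphi]$ or the window $[\varphi,\varphi+\eta]$. By \eqref{eq:wE}, the first increases $E$ and the second decreases it, by an amount $\asymp1/\log G$.

The Jacobi integral and \eqref{eq:EM} show that $|M|=G+O(1)$ for all time, and that $\ip mn=G\cos i+O(1)$ has the same increments as $E$. So we can move $i$ from one target to the next in $O(G\log G)$ revolutions. Starting from a curve \eqref{eq:init} for which $Ra_2$ has obliquity $i_0$, we obtain (a).

For an arbitrary solution with $|M(0)|=G$, both $E$ and $xy$ change by $O(1+t)$ in time $t$, see \eqref{eq:brun}. By \eqref{eq:Exy}, $|M|=G+O(\log G)$ for $0\le t\le G\log G$. By Lemma~\ref{lem:limit} and the Jacobi integral, $\ip mn$ changes by $O(1+t/\log G)$. Hence $\cos i$ changes by $O(t/(G\log G))+o(1)$, which proves (b).
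\end{proof}

For $e>0$ we work near $u=n$, where Lemma~\ref{lem:adm}(b) applies to every body. The flips also move $u$, so we have to change the energy and keep $u$ near $n$ at the same time.

\begin{lemma}\label{lem:block}
There is $\eta_0>0$ with the following property for large $G$. Suppose that the construction has reached the beginning of a revolution, that \eqref{eq:A} holds with $e\ge\delta$, and that $|u-n|\le\eta_0$. Choose a sign. Then the construction can be continued so that either an infinite revolution occurs or, after a number $\asymp G\log G$ of revolutions,
\[
|u-n|\le\eta_0\qquad\text{and}\qquad \pm(E_{\mathrm{final}}-E_{\mathrm{initial}})\asymp G .
\]
Meanwhile $|M|$ varies by $O(1)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:limit} and \eqref{eq:EM}, during $O(G\log G)$ revolutions $E$ varies by $O(G)$ and $|M|$ by $O(1)$. By the conservation laws, $|J|$ and $e$ vary by $O(\ell)$. So \eqref{eq:A} persists with the same $G$, if $\delta$ and $\Gamma$ are replaced by $\delta/2$ and $2\Gamma$ and the bound $e\le2$ is slightly relaxed. We describe $u$ in the orthonormal frame determined by $n$ and the Laplace vector. This frame turns by $O(\ell^2)=O(G^{-2})$ per revolution, so \eqref{eq:wu} remains valid in it.

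\emph{Choice of windows.} By Lemma~\ref{lem:adm}(b) and compactness, there is a small $\eta>0$ such that all our data with $|f|\le\eta$ and $|Ra_2-n|\le\eta$ lie in a compact admissible set $\cK$. We have $\ip n{\dot Qn}=3\kappa e\sin f/(|J|r^4)$. Hence there is $\eta_1\in(0,\eta/2)$ such that
\begin{equation}\label{eq:sign}
\pm\ip u{\dot Qu}\ge c\qquad\text{for}\quad |u-n|\le\eta_1,\quad \eta/4\le\pm f\le\eta .
\end{equation}
For each sign we fix three different anomalies $f_1,f_2,f_3$ inside this range. Let $s_j$ be the corresponding values of $s$, and regard $Z_j=Z_{s_j}$ as vector fields on the unit sphere. Put
\[
\Lambda(u)=\begin{cases}1-\ip un^2&\text{if }\omega_0\ne0,\\[2pt] \sum_j\ip{s_j}u^2&\text{if }\omega_0=0.\end{cases}
\]
This function has a non-degenerate minimum at $n$, and we consider it only near this point. We choose successively small positive numbers $\Lambda_1$, $\eta_0$ and $\Lambda_0$ so that, for both signs,
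\[
\{\Lambda\le4\Lambda_0\}\subset\{|u-n|\le\eta_0\}\subset\{\Lambda\le\Lambda_1\},\qquad
\{\Lambda\le2\Lambda_1\}\subset\{|u-n|\le\eta_1\}.
\]
Consider the annulus $\Lambda_0/2\le\Lambda\le2\Lambda_1$. We claim that for some $\theta>0$ the inequality
\begin{equation}\label{eq:good}
\min_jZ_j\Lambda<-3\theta
\end{equation}
holds on a fixed sector of it if $\omega_0\ne0$, and on all of it if $\omega_0=0$.

In the first case this follows from $Z_1\Lambda=-\cos i\,\sin^2i\,\sin2(\varphi-f_1)$, where $\varphi$ is the azimuth of $u$. In the second case $\sum_jZ_j=\frac12\nabla\Lambda\times u$, so $\sum_jZ_j\Lambda=0$. At a point of the annulus at least two of the numbers $\ip{s_j}u$ are non-zero, and the corresponding vectors $Z_j$ span the tangent plane. Since $d\Lambda\ne0$, the numbers $Z_j\Lambda$ are not all zero, and so one of them is negative. Compactness gives \eqref{eq:good}.

We take windows $W_j$ around $f_j$, inside the range \eqref{eq:sign}, so short that $|Z_s\Lambda-Z_j\Lambda|<\theta$ when the anomaly of $s$ lies in $W_j$.

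\emph{The rule.} In each revolution we read off $u$, with an error $o(1)$, when $f$ is close to $-\pi/2$. Then:
\begin{enumerate}
\item[(i)] if $Z_j\Lambda<-2\theta$ for some $j$, we use such a window $W_j$;
\item[(ii)] otherwise, if $\Lambda<2\Lambda_0$, we use $W_1$;
\item[(iii)] otherwise we make no flips.
\end{enumerate}

\emph{Its effect.} We divide the revolutions into groups of $\lceil K_1G\rceil$. If $\omega_0\ne0$, we take $K_1$ so large that the first term of \eqref{eq:wu} produces at least two turns about $n$ in a group; otherwise $K_1=1$. In both cases this term is tangent to the levels of $\Lambda$. So $\Lambda$ varies by $O(1/\log G)$ in a group.

If a group starts with $\Lambda\le\Lambda_0$, then all its revolutions use a window. If it starts with $\Lambda_0<\Lambda\le\frac32\Lambda_1$, then $u$ stays in the annulus and, by \eqref{eq:good}, case (i) occurs at least $cG$ times. By \eqref{eq:wE} and \eqref{eq:sign}, in either situation $\pm E$ increases by at least $cG/\log G$. The revolutions without flips contribute only $O(1)$ to this change.

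If the group starts with $\Lambda\ge3\Lambda_0$, then case (ii) does not occur. By \eqref{eq:wu}, case (i) decreases $\Lambda$ by at least $c/(G\log G)$, while case (iii) changes it by $O(G^{-2})$. Thus the group decreases $\Lambda$ by at least $c/\log G$. It follows that $\Lambda\le\Lambda_1+o(1)$ all the time, and that $\Lambda\le4\Lambda_0$ after $\lceil K_2\log G\rceil$ groups, for a suitable constant $K_2$. This proves the lemma.
\end{proof}

We call the sequence of revolutions in Lemma~\ref{lem:block} a \emph{positive} or a \emph{negative block}. By \eqref{eq:EM}, a block increases or decreases $|M|$ by an amount $\asymp1$.

On a circular orbit the Jacobi integral keeps the spin bounded. Any positive eccentricity removes this bound.

\begin{theorem}\label{thm:ell}
Let $A<B<C$, $\ell=0$ and $0<e<1$. There are constants $c,K>0$ such that:
\begin{enumerate}
\item[(a)] some solution satisfies $|M(t)|\ge c\,(t/\log t)^{1/2}$ for all large $t$;
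\item[(b)] every solution satisfies $|M(t)|\le K(t/\log t)^{1/2}$ for all large $t$;
\item[(c)] some solution satisfies $\liminf|M(t)|<\infty$ and $\limsup|M(t)|=\infty$ as $t\to\infty$.
\end{enumerate}
\end{theorem}
\begin{proof}
All revolutions have the same finite duration. We start from \eqref{eq:init} with $Ra_2=n$ and large $G$, rest until a new revolution begins, and then use positive blocks. In the $j$-th block $|M|\asymp G+j$. For large $j$ this block is reached at a time $t\asymp j^2\log j$, which gives (a). To get (c), we alternate longer and longer series of positive blocks with series of negative blocks which bring $|M|$ back to $G+O(1)$.

For any solution, $E\asymp|M|^2$ when $E$ is large. By Lemma~\ref{lem:limit}, $E\log E$ then increases by at most a constant in each revolution. This gives (b).
\end{proof}

\section{Instability of the orbit}\label{sec:orb}

Now let $\ell>0$. Suppose that initially the eccentricity is $e_0\le1$ and $|M-Ga_2|\le1$, with $\ell G\le\Gamma$. Put
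\begin{equation}\label{eq:estar}
e_*=\sqrt{e_0^2+\ell^2G^2/B}.
\end{equation}
The total energy is $\frac12(e_*^2-1)+O(\ell)$. The kinetic energy of rotation is non-negative, so the conservation laws and \eqref{eq:kep} give $e^2\le e_*^2+O(\ell)$. Our main result says that, in the limit $\ell\to0$, this is the only restriction on the eccentricity.

\begin{theorem}\label{thm:orbit}
Let $A<B<C$ and $\delta,\Gamma>0$. There are $\ell_0$, $G_0$ and $K$ such that the following holds for $0<\ell<\ell_0$.
\begin{enumerate}
\item[(a)] Take any $q,p$ with $|J|=1$ and eccentricity $e_0\in[\delta,1-\delta]$, any $R$ with $Ra_2=n$, and any $G\in[G_0,\Gamma/\ell]$. Let $e_1,e_2,\dots$ be a finite or infinite sequence in $[\delta,\min(1,e_*)-\delta]$. Then there are a solution of \eqref{eq:sys} with these initial values of $q,p,R$ and with $|M(0)-Ga_2|\le1$, and times $0=t_0<t_1<\cdots$, such that
\[
|e(t_j)-e_j|\le K\ell,\qquad 1\le t_j-t_{j-1}\le K\ell^{-2}\log(1/\ell).
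\]
For $t_{j-1}\le t\le t_j$ the eccentricity stays within $K\ell$ of the segment with ends $e_{j-1}$ and $e_j$.
\item[(b)] Take any solution with $|J(0)|=1$, $e(0)\le1$ and $|M(0)|\le\Gamma/\ell$. If its eccentricity stays in $[\delta,1]$ during a time interval and changes there by at least $\delta$, then the length of this interval is at least $K^{-1}\ell^{-2}\log(1/\ell)$.
\end{enumerate}
\end{theorem}
\begin{proof}
(a) We use the previous results with $\delta/2$ and $2(B+\Gamma^2)^{1/2}$ in place of $\delta$ and $\Gamma$. We start from \eqref{eq:init} and rest until a new revolution begins. As long as $\ell|M|$ is bounded, the conservation of angular momentum gives $|J|=1+O(\ell)$. Then the conservation of energy, \eqref{eq:kep} and \eqref{eq:EM} give
\begin{equation}\label{eq:eM}
e^2=e_*^2-\ell^2|M|^2/B+O(\ell).
\end{equation}
Put $G_j=\ell^{-1}\sqrt{B(e_*^2-e_j^2)}$ for $j\ge1$, so that $G_j\asymp1/\ell$. In the $j$-th transition we use blocks which move $|M|$ towards $G_j$, and we stop after the first block which passes this value. Then $|M|=G_j+O(1)$, and during the transition $|M|$ stays within $O(1)$ of the segment between its initial and final values.

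By \eqref{eq:eM} the eccentricity behaves as stated. In particular, \eqref{eq:A} continues to hold with the current scale, and $e\le1-\delta/2$. So all revolutions have bounded duration. A transition consists of $O(1/\ell)$ blocks, each of $O(\ell^{-1}\log(1/\ell))$ revolutions. This proves (a).

(b) As long as $|J|\ge1/2$ and $r$ is not less than a fixed positive constant, we have $h\ge-2$ and $V=O(1)$. The conservation laws then bound $h$ and $\ell|M|$ from above, and give $|J|=1+O(\ell)$ and $r\ge|J|^2/(1+e)\ge c$. By continuity these bounds hold for all time.

By \eqref{eq:kep}, $E$ changes by at least $c\ell^{-2}$ in the given time interval. As $E$ is bounded below, it crosses an interval of length $\asymp\ell^{-2}$ on which $|M|\asymp1/\ell$. By Lemmas~\ref{lem:rev} and~\ref{lem:limit} this requires at least $c\ell^{-2}\log(1/\ell)$ revolutions. Each of them lasts at least a time $c$.
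\end{proof}

Our estimates are uniform as the orbit becomes parabolic, so the construction can be carried through $e=1$.

\begin{theorem}\label{thm:escape}
Let $A<B<C$ and $\delta,\Gamma>0$, and let $\ell>0$ be sufficiently small.
\begin{enumerate}
\item[(a)] If, in Theorem~\ref{thm:orbit}(a), $e_*\ge1+\delta$ and the sequence is finite or empty, then the solution can be chosen so that $r\to\infty$ as $t\to+\infty$.
\item[(b)] Let $\delta\le\ell G\le\Gamma$, and let $e_1,e_2,\dots$ be a sequence in $[\delta,1-\delta]$. There is a solution with $r\to\infty$ and $|M|=G+O(1)$ as $t\to-\infty$, whose eccentricity takes successively the values $e_j+O(\ell)$. If the sequence is infinite, the solution can be chosen bounded for $t\ge0$. If it is finite, the solution can be chosen so that $r\to\infty$ as $t\to+\infty$.
\end{enumerate}
\end{theorem}
\begin{proof}
(a) After the last transition we use only negative blocks. Suppose that all revolutions of the resulting solution are finite. At their ends $e<1$, so \eqref{eq:eM} shows that $|M|\ge c/\ell$ and that \eqref{eq:A} continues to hold. Then the blocks go on for ever, and each of them decreases $|M|$ by at least $c$. This is impossible. So some revolution is infinite, and $r\to\infty$ by Lemma~\ref{lem:rev}.

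(b) We take the curve \eqref{eq:init} with $Ra_2=n$ and
\[
|J|=1,\qquad r=G,\qquad \dot r<0,\qquad h=\ell^2/G .
\]
In the part $t\le0$ of the initial revolution we have $r\ge G$. Since $\dot h=O(\ell^2r^{-4})$ and $\int r^{-2}dt=O(1)$, the energy $h$ varies there by $O(\ell^2G^{-2})$ and remains positive. So the anomaly $-\pi$ is never reached, and $r\to\infty$ as $t\to-\infty$.

We begin a positive block with this revolution. Formula \eqref{eq:wE} applies to it, because the part $t\le0$ contributes $O(G^{-2})$ to \eqref{eq:dE}. Instead of \eqref{eq:wu} we use the fact that $u=n+O(1/G)$ during this revolution.

The first group starts with $\Lambda=o(1)$. So each of its revolutions uses a window and decreases $h$ by at least $c\ell^2/\log G$. Hence $h<0$ at their future ends, and these ends are finite by Lemma~\ref{lem:rev}. After the first group $h\le-c\ell^2G/\log G$. This inequality persists, with a smaller $c$, while we use positive blocks, because within a group $E$ can fall by no more than $O(1)$. So no infinite revolution occurs, and we reach the value $e_1$. Relation \eqref{eq:eM} holds with $e_*^2=1+\ell^2G^2/B\ge1+\delta^2/B$. We now continue as in Theorem~\ref{thm:orbit}(a) and, for a finite sequence, finish as in part (a).
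\end{proof}

\section{Comments and Remarks}

Along the solutions of Theorems~\ref{thm:orbit} and~\ref{thm:escape} the distance between the bodies is bounded below independently of $\ell$. The force differs from the Keplerian one by $O(\ell^2)$ at all times, and there is no dissipation. The vector $J$ is constant up to $O(\ell)$, so the semi-major axis $|J|^2/(1-e^2)$ changes together with the eccentricity. The condition $|M|\asymp1/\ell$ means that the rotational velocity of the particles of the body is comparable with its orbital velocity. Such a spin need not be present initially. By Theorem~\ref{thm:orbit}, a body with initial spin $G_0$, independent of $\ell$, can acquire it by making its own orbit almost circular.

We have proved the existence of unstable solutions, and we make no claim that they are typical. By continuous dependence, a finite sequence of transitions is performed by an open set of solutions, but we have no useful estimate of its measure.

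The constants in our theorems are not uniform as the body becomes axially symmetric. In this limit $\nu^2=AC/((B-A)(C-B))$ tends to infinity, and the non-constant terms of \eqref{eq:Phi2} become exponentially small. A symmetric free top has no separatrices, so the symmetric satellite of \cite{MP} is not covered by our method. Neither have we included the magnetic torque considered there. It adds a term to \eqref{eq:brun} which is in general larger than the ones we used, and so it requires a different scaling.

\section*{Appendix}

Here we prove Lemma~\ref{lem:pass}. Put $\epsilon=1/G$. We allow complex initial conditions in a neighbourhood, of small fixed radius, of the real set described in the lemma. The time stays real, $R\in\mathrm{SO}(3,\mathbb C)$, and the scalar product is extended bilinearly. Then \eqref{eq:xyz} and \eqref{eq:brun} remain true. It suffices to prove that in this neighbourhood \eqref{eq:pass} and \eqref{eq:close} hold uniformly and $\bar R$ is bounded. The statements about derivatives then follow from Cauchy's estimates. Below, $X$ and $Y$ denote the initial values.

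\emph{Comparison with a free flip.} Put
\[
\sigma_0=-g/\nu=\log(\epsilon^{3/2}X/2),\qquad R^0(\tau)=R(0)\exp(g\hat a_2)F(\sigma_0+\tau).
\]
We may assume that $|\operatorname{Im}\sigma_0|<1/2$. Then $R^0$ and its inverse are bounded, and $R^0(0)=R(0)+O(\epsilon^{3/2})$. We introduce variables $\varrho$ and $\sigma$ by
\[
\epsilon x=\varrho\sech\sigma,\qquad \epsilon z=-\varrho\tanh\sigma .
\]
Initially $\varrho=\epsilon z(0)+O(\epsilon^3)$ and $\sigma=\sigma_0+O(\epsilon)$. Consider the largest initial part of $[0,\tau_0]$ on which
\begin{equation}\label{eq:boot}
\begin{gathered}
|y|\le1,\qquad|\varrho-1|\le\tfrac12,\qquad|\sigma-\sigma_0-\tau|\le\tfrac12,\\
|R-R^0|\le1,\qquad |q-q(0)|+|p-p(0)|\le\epsilon^{1/2}.
\end{gathered}
\end{equation}
There the torque is bounded, $|\cosh\sigma|=O(\epsilon^{-3/2})$ and $|x|\ge c\epsilon^{1/2}$. The vectors $q$, $p$ and $m$ change by $O(\epsilon\tau_0)$. By \eqref{eq:xyz},
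\[
(\epsilon x)'=(\epsilon z)(\epsilon x)+O(\epsilon^2),\qquad(\epsilon z)'=-(\epsilon x)^2+O(\epsilon^2).
\]
In the new variables these equations read
\[
\varrho'=O(\epsilon^2),\qquad \sigma'=\varrho+O(\epsilon^2|\cosh\sigma|).
\]
Therefore
\begin{equation}\label{eq:rs}
\varrho=\epsilon z(0)+O(\epsilon^2\tau_0),\qquad \sigma=\sigma_0+\tau+O(\epsilon^{1/2}\tau_0).
\end{equation}
So $\epsilon M$ differs from its value on the free flip by $O(\epsilon^{1/2}\tau_0)$. The derivative of $R(R^0)^{-1}$ is of the same order, and hence
\begin{equation}\label{eq:RR}
R=R^0+O(\epsilon^{1/2}\tau_0^2).
\end{equation}

\emph{The variable $y$.} Let $b_0=b(0)$ and
\[
\Psi=xy-k\bigl(\ip b{Qb}-\ip{b_0}{Qb_0}\bigr),
\]
so that $\Psi(0)=\epsilon XY$. By \eqref{eq:brun},
\[
\Psi'=\frac\epsilon\lambda\Bigl(k\ip{b_0}{\dot Qb_0}-k\ip b{\dot Qb}+\frac{\gamma}{r^7}\,\epsilon x\,P_-(R^Tq)+O(\epsilon)\Bigr).
\]
By \eqref{eq:rs} and \eqref{eq:RR}, $\Psi'/\epsilon$ differs by $O(\epsilon^{1/2}\tau_0^2)$ from the integrand of $\Phi(g)$ at the point $\sigma_0+\tau$. This integrand is holomorphic in the strip $|\operatorname{Im}\sigma|<1$ and decays exponentially in both directions. Hence $\Psi=O(\epsilon)$.

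We have $m=R(xd_++yd_-)+zb$, and both $\epsilon\tau_0$ and $|x(0)|+|y(0)|$ are $O(|x|)$. Thus $zb=z(0)b_0+O(|x|+|y|)$, and so
\[
z^2bb^T=z(0)^2b_0b_0^T+O\bigl(G(|x|+|y|)\bigr).
\]
Taking the trace we see that $z^2-z(0)^2$ obeys the same error bound. It follows that $bb^T-b_0b_0^T=O(\epsilon(|x|+|y|))$, that is,
\begin{equation}\label{eq:xy}
xy=\Psi+O\bigl(\epsilon(|x|+|y|)\bigr).
\end{equation}
Dividing by $x$ and using $|x|\ge c\epsilon^{1/2}$, we find $y=O(\epsilon^{1/2})$.

\emph{Conclusion.} For large $G$ all the inequalities in \eqref{eq:boot} are thus strict, so our estimates hold on the whole of $[0,\tau_0]$. They give \eqref{eq:close}, the boundedness of $\bar R$ and the estimate of $(\bar q,\bar p)$. Since $\sigma_0+\tau_0=\log(2\epsilon^{-3/2}X)$, formulae \eqref{eq:rs} give $\bar X=1/X+o(1)$ and $\bar z=-z(0)+o(1)$. Moving the path of integration in $\Phi$ to the line $\sigma_0+\R$, we obtain
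\[
\Psi(\tau_0)=\epsilon\bigl(XY+\Phi(g)+O(\epsilon^{1/2}\tau_0^3)\bigr).
\]
At $\tau_0$ the error term in \eqref{eq:xy} is $O(\epsilon^{3/2})$. Therefore $\bar X\bar Y=XY+\Phi(g)+o(1)$, which completes the proof of \eqref{eq:pass}.

\end{document}
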